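\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}

\theoremstyle{plain}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}
\newtheorem{example}{Example}
\newtheorem{algorithm}{Algorithm}

\newcommand{\Mend}{\hfill$\vartriangleleft$}
\newcommand{\PP}{\mathbb{P}}
\renewcommand{\AA}{\mathbb{A}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\kb}{\bar{k}}

\title{Unirationality of real and complex\\ del Pezzo varieties of degree one}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
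We prove that every smooth complex double Veronese cone is unirational.
This was the last family of Fano threefolds of index at least two for which
unirationality was open. More generally, every del Pezzo variety of degree one
and dimension at least three is unirational, both over the complex and over the
real numbers. A corollary is that a real del Pezzo variety of dimension at least
three is unirational if and only if it has a real point.
The proof yields an algorithm that parametrizes a general double Veronese cone
over any field of characteristic zero, starting from a general line that is
defined over this field.
\end{abstract}

\tableofcontents

\section{Introduction}

A general tangent line of a cubic hypersurface meets the hypersurface in exactly
one further point. This ancient observation is behind the classical
parametrizations of cubics by rational functions. Varieties that admit such a
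parametrization, not necessarily one-to-one, are called \emph{unirational}.
Deciding unirationality remains difficult, even for threefolds that are given by
a single equation of low degree.

In Theorem~\ref{thm:main} we prove unirationality for the smooth hypersurfaces
\begin{equation}
\label{eqn:X}
X\colon\quad y^2=x^3+f(z_0,\ldots,z_{n-1})\,x+g(z_0,\ldots,z_{n-1})
\end{equation}
in the weighted projective space $\PP(1^n,2,3)$, where $n\geq 3$ and the forms
$f$ and $g$ have degree 4 and 6. These are the \emph{del Pezzo varieties of
degree one} (see \S\ref{sec:dp}). The theorem is stated for the large fields of
\S\ref{sec:large}, under a hypothesis that always holds over $\CC$ and $\RR$.

If $n=3$, then $X$ is known as a \emph{double Veronese cone}, and $X$ is not
rational \cite{gri}. There are 17 families of complex Fano threefolds of Picard
rank one. The unirationality of the general member was open in three cases:
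quartic threefolds, sextic double solids and double Veronese cones
(see \cite{ip} and \cite[Introduction]{mas}).
Corollary~\ref{cor:main}.a) settles the third case for all smooth members.

\begin{corollary}
\textbf{(unirationality of del Pezzo varieties)}
\label{cor:main}
\begin{itemize}[topsep=0pt,itemsep=0pt]
\item[\textbf{a)}]
Every smooth complex double Veronese cone is unirational.
More generally, every complex Fano manifold of dimension $n$ and index at least
$n-1$ is unirational.
\item[\textbf{b)}]
A real del Pezzo variety of dimension at least three is $\RR$-unirational if and
only if it has a real point. Those of degree one are always $\RR$-unirational.
\item[\textbf{c)}]
A del Pezzo variety of degree one and dimension at least three over a number
field is unirational over all archimedean completions, and over all but finitely
many non-archimedean completions.
\end{itemize}
\end{corollary}

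The new content of Corollary~\ref{cor:main} is the case of degree one.
The higher degrees follow from classical results on surfaces
\cite{man,kol02,stva}.

Cheltsov, Loginov, Orlov and Prokhorov recently proved that real del Pezzo
\emph{surfaces} of degree one are unirational \cite[Theorem~1.7]{clop}.
Massarenti used their construction to find the first smooth unirational double
Veronese cones \cite{mas}. His family has codimension 13 in the space of all
sextics. Singular double Veronese cones were studied by Prokhorov \cite{pro}.
Our proof does not depend on these articles.

Our starting point is Lubbes' classification of the families of rational curves
of minimal degree that cover a real rational surface \cite{lub}. On del Pezzo
surfaces of degree one, some of these families are defined by contact conditions
instead of by linear series. Their parameter curves need not be rational, and so
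they do not lead to a parametrization of the surface. We impose contact
conditions on curves in the ambient space instead.

The idea for Theorem~\ref{thm:main} is as follows. A \emph{weighted line} in
$\PP(1^n,2,3)$ meets $X$ in six points. If five of them coincide at a point $p$,
then the sixth depends rationally on the weighted line. For $n=2$ this
construction is due to Salgado and van Luijk \cite{svl}, who generalized work of
Ulas. They showed that such weighted lines at $p$ form a curve of genus at most
one, and used this curve to produce rational points. We show that if $n\geq3$ and
$p$ is general, then the weighted lines with contact of order five at $p$ form a
\emph{smooth del Pezzo variety of degree two} and dimension $n-1$. If $p$ moves
along a suitable rational curve, then these varieties form a unirational
$n$-fold, and the sixth intersection points fill up $X$.

We borrow two further ideas. Parametrizing by means of lines with high contact
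is classical for quartics \cite{seg} and for double covers of large dimension
\cite{cmm}. Pulling back a del Pezzo fibration along a rational curve in its total
space is the method of \cite[Corollary~1.8]{kol99}.

In \S\ref{sec:alg} we make the parametrization explicit in
Algorithm~\ref{alg:par}. It follows that the double Veronese cones that are
unirational over $\QQ$ are Zariski dense among all double Veronese cones.

\section{Preliminaries}

\subsection{}
\label{sec:dp}

All fields have characteristic zero, and $\kb$ denotes the algebraic closure of a
field $k$. A variety $X$ over $k$ is \emph{$k$-unirational} if there is a
dominant rational map $\AA^N\dashrightarrow X$ over $k$ for some $N$. Points,
fibers and tangent spaces are taken over $\kb$ unless we say otherwise.

A \emph{del Pezzo variety} of dimension $n\geq 2$ is a smooth projective
geometrically integral variety $X$ such that, over $\kb$, one has $-K_X=(n-1)H$
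for an ample divisor $H$. Its \emph{degree} is $d:=H^n$. If $X(k)\neq\emptyset$,
then $H$ can be chosen over $k$. We recall the following from \cite{fuj}
(see also \cite{kp}).
\begin{itemize}[topsep=0pt,itemsep=0pt]
\item If $d\geq3$, then $H$ is very ample.
\item If $d=2$, then $X$ is a double cover of $\PP^n$ that is branched along a
smooth quartic.
\item If $d=1$, then $|H|$ has a unique base point, which is therefore a
$k$-point, and $X$ is a sextic in the smooth locus of $\PP(1^n,2,3)$.
\end{itemize}
In the last case we complete the square and the cube, and rescale, to bring the
equation into the form \eqref{eqn:X} over $k$. We put
\[
F:=y^2-x^3-fx-g \qquad\text{and}\qquad \Delta:=4f^3+27g^2.
\]
Since $X$ is smooth, the gradient of $F$ vanishes only at the origin of
$\AA^{n+2}$. Moreover $\Delta\neq0$, as otherwise $F=y^2-(x-h)^2(x+2h)$ for some
form $h$.

\subsection{}
\label{sec:chart}

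We use the chart $z_0=1$ with coordinates $u=(z_1,\ldots,z_{n-1})$, $x$ and $y$.
Let $G(u,x):=x^3+f(1,u)x+g(1,u)$ and
\[
X^\circ:=\{~(u,x,y)~|~y^2=G(u,x),~ y\neq0,~ \Delta(1,u)\neq 0~\}.
\]
If $\Delta(1,u)\neq0$, then $y^2=G(u,x)$ defines an elliptic curve $E_u$.
The functions $u$ and $x$ are \'etale coordinates on $X^\circ$, and we set
$\varphi_j:=\partial^jy/\partial x^j$. The polynomial
\[
\psi:=2GG_{xx}-G_x^2=3x^4+6fx^2+12gx-f^2
\]
is the third division polynomial of $E_u$, and $\psi_x=12G$. Hence
\begin{equation}
\label{eqn:phi}
\varphi_2=\frac{\psi}{4y^3}
\qquad\text{and}\qquad
\varphi_3=\frac{3(8G^2-\psi G_x)}{8y^5}.
\end{equation}
Neither function is identically zero, since $\psi$ and $8G^2-\psi G_x$ have
leading terms $3x^4$ and $-x^6$. At a zero of $\varphi_2$ one has
$\varphi_3=3/y\neq0$.

\subsection{}
\label{sec:large}

A field $k$ is \emph{large} if the $k$-points are Zariski dense on every
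irreducible $k$-variety that has a smooth $k$-point. Algebraically closed fields,
real closed fields and $p$-adic fields are large \cite[2.3]{kol99}. We call a
variety \emph{rationally connected} if its smooth projective models are
rationally connected over $\kb$.

\begin{proposition}
\textbf{(rationally connected varieties)}
\label{prp:rc}
\begin{itemize}[topsep=0pt,itemsep=0pt]
\item[\textbf{a)}] Del Pezzo varieties are rationally connected.
\item[\textbf{b)}] If the target and the general fiber of a dominant morphism of
varieties are rationally connected, then so is the source.
\item[\textbf{c)}] Let $V$ be a smooth projective rationally connected variety
over a large field $k$. If $\sigma\in V(k)$ and $N\subsetneq T_\sigma V$ is a
linear subspace, then there is a $k$-morphism $\gamma\colon\PP^1\to V$ such that
$\gamma(0)=\sigma$ and $\gamma'(0)\notin N$.
\end{itemize}
\end{proposition}

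\begin{proof}
Assertion a) holds for all Fano manifolds \cite{cam,kmm}, and b) is
\cite[Corollary~1.3]{ghs}.

By \cite[Theorem~1.4 and Remark~1.10]{kol99} there is a $k$-morphism
$\gamma_0\colon\PP^1\to V$ such that $\gamma_0(0)=\sigma$ and $\gamma_0^*T_V$ is
ample. Thus $H^1(\gamma_0^*T_V(-1))=H^1(\gamma_0^*T_V(-2))=0$. By the first
vanishing, the scheme of morphisms $\gamma$ with $\gamma(0)=\sigma$ is smooth at
$\gamma_0$. By the second, the map $\gamma\mapsto\gamma'(0)$ has surjective
differential at $\gamma_0$. So $\gamma'(0)\notin N$ holds on a dense open subset
of the component through $\gamma_0$. This subset has a $k$-point, because $k$ is
large.
\end{proof}

\subsection{}
\label{sec:dp2}

Let $Q\subset\PP(1^{m+1},2)$ with $m\geq2$ be defined over a field $K$ by
$\beta^2=q(c_0,\ldots,c_m)$, where $q$ is a smooth quartic. Let
$\kappa\colon Q\to\PP^m$ be the double cover. We call a point $\omega\in Q$
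\emph{good} if there is a plane $\Lambda$ through $\kappa(\omega)$ with the
following property: the surface $\kappa^{-1}(\Lambda)$ is smooth, and $\omega$
lies neither on its ramification curve nor on one of its exceptional curves.

This is an open condition on pairs $(\omega,\Lambda)$, also when $Q$ varies in a
family, since the exceptional curves in a smooth family of del Pezzo surfaces
form a proper family. Hence the good points form an open subset in any family of
such varieties $Q$. By Bertini's theorem they are dense in each $Q$.

Suppose that $m=2$ and that $\omega=(c,\beta)$ is good with $c_0\neq0$. For a
scalar $e$, we put $\hat e:=(0,1,e)$ and let $\beta+\beta_1t+\beta_2t^2+\ldots$ be
the square root of $q(c+\hat et)$ with constant term $\beta$. Then
\[
(\beta+\beta_1t+\beta_2t^2)^2-q(c+\hat et)=t^3(A'+B't)
\]
for some $A'$ and $B'$, and we define the following point of $Q$:
\[
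\nu_e(\omega):=\bigl(B'c-A'\hat e~:~B'^2\beta-A'B'\beta_1+A'^2\beta_2\bigr).
\]

The next lemma is essentially \cite[Theorem~29.4]{man}; see also
\cite[Corollary~3.3]{stva}. We include the proof, since we need the explicit map
in \S\ref{sec:alg}.

\begin{lemma}
\textbf{(del Pezzo varieties of degree two)}
\label{lem:dp2}
\\
If $Q$ has a good $K$-point $\omega$, then $Q$ is $K$-unirational. If moreover
$m=2$ and $c_0(\omega)\neq0$, then $(e_1,e_2)\mapsto\nu_{e_2}(\nu_{e_1}(\omega))$
is a dominant rational map $\AA^2\dashrightarrow Q$.
\end{lemma}

\begin{proof}
Suppose first that $m=2$. After a linear change of coordinates we have
$c_0(\omega)\neq0$. Let $Q'$ be the blowup of $Q$ in $\omega$, with exceptional
curve $E$. The preimages of the lines through $\kappa(\omega)$ are irreducible and
smooth at $\omega$. Their strict transforms form the pencil $|-K_{Q'}|$, and
therefore $Q'$ is a del Pezzo surface of degree one. The base point of the pencil
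is the second point $\bar\omega$ over $\kappa(\omega)$.

Let $D_e$ be the preimage of the line through $c$ and $\hat e$, for general $e$.
On $D_e$ one has $3\omega+\nu_e(\omega)\sim-2K_Q\sim2(\omega+\bar\omega)$, so that
$\nu_e(\omega)\sim2\bar\omega-\omega$. Thus $e\mapsto\nu_e(\omega)$ parametrizes
the image of $E$ under the Bertini involution of $Q'$. This image has class
$-2K_{Q'}-E$. It follows that the points $\nu_e(\omega)$ sweep out an irreducible
curve $C_\omega\subset Q$ of anticanonical degree four, with a triple point at
$\omega$.

The curve $C_\omega$ is not an exceptional curve, is not the ramification curve
and is not contained in $c_0=0$. So the construction applies to a general point
$\omega'\in C_\omega$. Each curve $C_{\omega'}$ is singular at $\omega'$, and has
only finitely many singular points. Hence infinitely many of the curves
$C_{\omega'}$ are distinct, and the map is dominant.

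Now suppose that $m>2$. The $K$-points are dense in the Grassmannian of planes
through $\kappa(\omega)$, so we may choose $\Lambda$ over $K$. Let
$L\subset\Lambda$ be a $K$-line through $\kappa(\omega)$. The planes that contain
$L$ form a $\PP^{m-2}$. By openness, the preimage of the generic such plane is a
smooth surface over $K(\PP^{m-2})$ on which $\omega$ is good. This surface is
unirational by the first case, and its function field is $K(Q)$.
\end{proof}

\section{Unirationality in degree one}
\label{sec:main}

In this section $X$ is a smooth hypersurface as in \eqref{eqn:X} with $n\geq 3$.

\subsection{}
\label{sec:lines}

Let $\PP^1$ have coordinates $(s:t)$, let $o:=(1:0)$ and let
\[
\cE:=\cO(1)^{\oplus n}\oplus\cO(2)\oplus\cO(3).
\]
A \emph{weighted line} is an element $\ell\in H^0(\cE)$. Thus $\ell$ is a tuple
of binary forms that can be substituted for $(z,x,y)$, and $F(\ell)$ is a binary
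sextic. We write $\ell_0$ for the $z_0$-component of $\ell$.

Suppose that $p=(u,x,y)\in X^\circ$ and
$w=(v,a,b)\in\AA^{n-1}\times\AA^1\times\AA^1$. Let
\[
\tilde y(t)=y+y_1t+y_2t^2+\ldots
\]
be the square root of $G(u+vt,\,x+at+bt^2)$ with constant term $y$. We give $v$
and $a$ weight one and $b$ weight two. Then $y_i$ is a form of degree $i$ in $w$,
whose coefficients are regular functions on $X^\circ$. By Taylor's formula,
\begin{equation}
\label{eqn:y34}
y_3|_{v=0}=\varphi_2\,ab+\tfrac16\varphi_3\,a^3,
\qquad
y_4|_{v=0}=\tfrac12\varphi_2\,b^2+\tfrac12\varphi_3\,a^2b+\tfrac1{24}\varphi_4\,a^4.
\end{equation}
We truncate $\tilde y$ and obtain the weighted line
\[
\ell_{p,w}:=\bigl(s,~~us+vt,~~xs^2+ast+bt^2,~~ys^3+y_1s^2t+y_2st^2+y_3t^3\bigr).
\]

\begin{definition}
\textbf{(osculating lines and residual map)}
\label{def:W}
\\
We define $W\subset X^\circ\times(\AA^{n+1}\setminus\{0\})$ by the equation
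$y_4=0$. The same equation defines
$S\subset\{\varphi_2\neq0\}\times\PP(1^n,2)$. The projections to $X^\circ$ are
denoted by $\pi$, and their fibers by $W_p$ and $S_p$. For $(p,w)\in W$ one has
\[
F(\ell_{p,w})=t^5(As+Bt),
\]
where $A$ and $B$ are forms in $w$ of degree 5 and 6. On the open set where
$v\neq0$ and $A\neq0$, the \emph{residual map} is
\[
\rho(p,w):=\ell_{p,w}(B,-A)\in X.
\]
Rescaling $w$ amounts to rescaling $t$. Therefore $\rho$ descends to $S$, and we
use the same letter for the induced map.
\Mend
\end{definition}

Let $\ell$ be any weighted line with $\ell_0=s$ and $\ell(1,0)\in X^\circ$. Let
$\hat y(t)$ be the last component of $\ell(1,t)$, and let $\tilde y(t)$ be the
series that is defined by the other components. Then
$F(\ell(1,t))=(\hat y-\tilde y)(\hat y+\tilde y)$, and the second factor is a
unit. So $t^5$ divides $F(\ell)$ if and only if
$\hat y\equiv\tilde y \bmod t^5$. This argument is valid over any $k$-algebra.
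Hence $(p,w)\mapsto\ell_{p,w}$ identifies $W$, as a scheme, with
\begin{equation}
\label{eqn:W}
\{~\ell~|~\ell_0=s,~~\ell(1,0)\in X^\circ,~~\ell(1,t)\text{ is not constant},~~
t^5\text{ divides }F(\ell)~\}.
\end{equation}

\begin{example}
\textbf{(osculating lines at a point)}
\label{exm:S}
\\
Let $X$ be the smooth threefold
$y^2=x^3+z_0^6+z_0^2(z_1^4+z_2^4)+z_1^6+z_2^6$, and let $p$ be the point with
$u=0$, $x=2$ and $y=3$. One has
$(\varphi_2,\varphi_3,\varphi_4)=(\frac23,-\frac13,\frac49)$ at $p$, so that
\[
y_4=\tfrac13b^2-\tfrac16a^2b+\tfrac1{54}a^4+\tfrac16(v_1^4+v_2^4).
\]
Thus $S_p$ is the del Pezzo surface $(12b-3a^2)^2=a^4-72(v_1^4+v_2^4)$.
If we omit the term $z_0^2(z_1^4+z_2^4)$, then $X$ is still smooth, but $S_p$
becomes singular. We will see that this happens only for special points $p$.
\Mend
\end{example}

\subsection{}

For $\ell\in W$ we consider the map of sheaves
\[
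D\colon\cE\to\cO(6),\qquad \xi\mapsto\sum_i(\partial_iF)(\ell)\,\xi_i.
\]
On global sections, $D$ is the differential at $\ell$ of the map
$\ell\mapsto F(\ell)$. By \S\ref{sec:dp}, the map $D$ is surjective at every
point of $\PP^1$ at which $\ell$ does not vanish. In particular it is surjective
at $o$. Let $\cK_r\subset\cE$ be the sheaf of sections $\xi$ such that $D(\xi)$
vanishes at $o$ to order at least $r$, and let $\cK_\infty:=\ker D$.

We will use three global sections of $\cE$:
\[
\varepsilon:=s\,\partial_s\ell+t\,\partial_t\ell,\qquad
\theta:=t\,\partial_t\ell,\qquad
\eta:=t\,\partial_s\ell.
\]
They satisfy $D(\varepsilon)=6F(\ell)$, $D(\theta)=t\,\partial_tF(\ell)$ and
$D(\eta)=At^6$. Moreover, $\varepsilon_0=s$ and $\eta_0=t$. It follows from
\eqref{eqn:W} that
\begin{equation}
\label{eqn:T}
T_\ell W=\{~\xi\in H^0(\cK_5)~|~\xi_0=0~\}
\quad\text{and}\quad
H^0(\cK_5)=T_\ell W\oplus\langle\varepsilon,\eta\rangle.
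\end{equation}

The following lemma adapts the usual argument that rational curves through a
general point are free. It allows us to treat every smooth $X$, and not only a
general one.

\begin{lemma}
\textbf{(osculating lines at a general point are free)}
\label{lem:free}
\\
If $p\in X^\circ$ is general, then the following equivalent statements hold for
every $\ell\in W_p$:
\begin{enumerate}[topsep=0pt,itemsep=0pt]
\item The bundle $\cK_5$ is generated by its global sections.
\item The map $H^0(\cE(-o))\to t\,\kb[t]/t^6\,\kb[t]$ that is induced by $D$ is
surjective.
\end{enumerate}
\end{lemma}

\begin{proof}
We twist the exact sequence $0\to\cK_5\to\cE\to\cO(6)|_{5o}\to0$ by $\cO(-o)$.
Since $H^1(\cE(-1))=0$, both statements are equivalent to $H^1(\cK_5(-1))=0$.
By (2), they fail on a closed subset $Z\subset W$.

Suppose by contradiction that $Z$ dominates $X^\circ$. We partition $Z$ according
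to the order of vanishing $r\in\{5,6,\infty\}$ of $F(\ell)$ at $o$. Some part has
an irreducible component $Z'$ that dominates $X^\circ$. We give $Z'$ the reduced
structure and take a general point $\ell\in Z'$, with $p=\pi(\ell)$. By generic
smoothness, the map $T_\ell Z'\to T_pX$, $\xi\mapsto\xi(o)$, is surjective.

The order of vanishing equals $r$ everywhere on $Z'$, and thus
$T_\ell Z'\subset H^0(\cK_r)$. Also $\varepsilon\in H^0(\cK_r)$. Let
$M\subset\cE|_o$ be the kernel of $D$ at $o$. It has dimension $n+1$ and is
spanned by $T_pX$ and $\varepsilon(o)$. Therefore evaluation at $o$ maps
$H^0(\cK_r)$ onto $M$. We make a case distinction.

Suppose that $r$ is finite. We choose a frame $e_0,\ldots,e_{n+1}$ of $\cE$ near
$o$ such that $D(e_0)=1$ and $D(e_i)=0$ for $i>0$. Then
$t^re_0,e_1,\ldots,e_{n+1}$ is a frame of $\cK_r$, so the kernel of
$\cK_r|_o\to M$ is spanned by $t^re_0$. The section $\theta$ vanishes in
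$\cE|_o$. Since the characteristic is zero, $D(\theta)$ vanishes at $o$ to order
exactly $r$. Hence $\theta$ is a section of $\cK_r$ that spans this kernel, and
$H^0(\cK_r)$ generates $\cK_r$ at $o$. A bundle on $\PP^1$ with this property has
no summand of negative degree, so $H^1(\cK_r(-1))=0$. The quotient $\cK_5/\cK_r$
has finite support, and thus $H^1(\cK_5(-1))=0$.

Suppose that $r=\infty$. Then $v\neq0$, as otherwise $\ell(1,t)$ would be a
non-constant map from $\AA^1$ to the elliptic curve $E_u$. So $\ell$ vanishes
nowhere on $\PP^1$ and $D$ is surjective. Hence $\cK_\infty$ is a subbundle of
$\cE$ with fiber $M$ at $o$, and $H^1(\cK_\infty(-1))=0$ as before. Since
$\cK_5/\cK_\infty\cong\cO(6)(-5o)\cong\cO(1)$, we find again that
$H^1(\cK_5(-1))=0$.

In both cases we contradict $\ell\in Z$.
\end{proof}

\begin{proposition}
\textbf{(the variety of osculating lines)}
\label{prp:S}
\begin{itemize}[topsep=0pt,itemsep=0pt]
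\item[\textbf{a)}]
If $p$ is general, then $W_p$ is smooth, and $S_p$ is a double cover of
$\PP(T_pX)\cong\PP^{n-1}$ that is branched along a smooth quartic. Moreover, $A$
does not vanish identically on $W_p$.
\item[\textbf{b)}]
The schemes $W$ and $S$ are geometrically integral, and $S$ is rationally
connected.
\end{itemize}
\end{proposition}

\begin{proof}
a) The weighted lines with $\ell_0=s$ and $\ell(1,0)=p$ form an affine space. Its
tangent space consists of the $\xi\in H^0(\cE(-o))$ with $\xi_0=0$. At a point
$\ell\in W_p$, this tangent space is a complement to $\eta$ in $H^0(\cE(-o))$, and
$D(\eta)\equiv0\bmod t^6$. So by Lemma~\ref{lem:free}.(2), the coefficients of
$t,t^2,\ldots,t^5$ in $F(\ell(1,t))$ have independent differentials on the affine
space, at every point of $W_p$. The first four coefficients define $W_p$ by
\eqref{eqn:W}, and the fifth is $A$. Thus $W_p$ is smooth and $A$ has nonzero
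differential on $W_p$.

By \eqref{eqn:y34}, the coefficient of $b^2$ in $y_4$ is $\varphi_2(p)/2\neq0$. We
complete the square and write the equation $y_4=0$ as
\begin{equation}
\label{eqn:Sp}
\beta^2=q(v,a),\qquad\text{where}\quad\beta=b+(\text{a quadratic form in }v,a).
\end{equation}
The quartic $q$ is smooth, because $W_p$ is smooth. Finally, $(v,a)$ are the
coordinates of a tangent vector at $p$.

b) The functions $\varphi_2$ and $\varphi_3$ have no common zero. So by
\eqref{eqn:y34}, the form $y_4$ is nonzero for every $p\in X^\circ$. Hence every
fiber of the hypersurface $W$ has dimension $n$, and every component of $W$
dominates $X^\circ$. The general fiber is smooth and irreducible by a). Therefore
$W$ is geometrically integral, and so is $S$. The general fiber $S_p$ is a del
Pezzo variety, so $S$ is rationally connected by Proposition~\ref{prp:rc}.[a,b].
\end{proof}

\begin{lemma}
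\textbf{(the residual map is dominant)}
\label{lem:dom}
\\
The rational map $\rho\colon S\dashrightarrow X$ is dominant.
\end{lemma}

\begin{proof}
Let $p$ be general. By Proposition~\ref{prp:S}.a) there is an $\ell\in W_p$ with
$v\neq0$ and $A\neq0$, and $W$ is smooth at $\ell$. The vector $c:=(B,-A)$
represents a simple root of $F(\ell)$ that is different from $o$. Put
\[
P:=\ell(c)\in\AA^{n+2}
\qquad\text{and}\qquad
\Pi:=\langle\,\partial_s\ell(c),~\partial_t\ell(c)\,\rangle\subset\kb^{n+2}.
\]
The $z$-part of $P$ is nonzero, because $v\neq0$. So the tangent space of $X$ at
$\rho(\ell)$ is $\ker(dF_P)/\langle\varepsilon(c)\rangle$, where
$\varepsilon(c)\in\Pi$ is the Euler vector at $P$. Since the root is simple,
$dF_P$ does not vanish on $\Pi$. It follows that $\Pi$ is a plane and that the
natural map
\[
T_{\rho(\ell)}X\to\kb^{n+2}/\Pi
\]
is an isomorphism. By the chain rule, this isomorphism identifies $d\rho$ with
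\begin{equation}
\label{eqn:drho}
T_\ell W\to\kb^{n+2}/\Pi,\qquad\xi\mapsto\xi(c)\bmod\Pi.
\end{equation}
The sheaves $\cK_5$ and $\cE$ agree away from $o$. Thus by
Lemma~\ref{lem:free}.(1), evaluation at $c$ maps $H^0(\cK_5)$ onto $\kb^{n+2}$.
Both $\varepsilon(c)$ and $\eta(c)$ lie in $\Pi$. We conclude from \eqref{eqn:T}
that $d\rho$ is surjective at $\ell$.
\end{proof}

\begin{lemma}
\textbf{(the residual map on a fiber)}
\label{lem:fin}
\\
If $p$ is general, then the restriction of $\rho$ to $S_p$ is generically finite
onto its image.
\end{lemma}

\begin{proof}
The $z_0$-coordinate of $\rho$ is $B$, so $B$ is not identically zero on $S$ by
Lemma~\ref{lem:dom}. Hence $v\neq0$ and $AB\neq0$ on a dense open subset
$U\subset S_p$. Each point of $U$ has a unique representative $w=(v,a,b)$ with
$A=-B$, and its image under $\rho$ is $\ell_{p,w}(1,1)$. This image equals a given
point $(u',x',y')$ if and only if
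\[
v=u'-u,\qquad b=x'-x-a,\qquad y+y_1+y_2+y_3=y'.
\]
We substitute the first two equations into the third. By \eqref{eqn:y34}, the
result is a cubic equation in $a$ with leading coefficient
$\varphi_3(p)/6\neq0$. Thus the fibers of $\rho|_U$ have at most three points.
\end{proof}

\subsection{}

\begin{definition}
\textbf{(good and regular points)}
\label{def:reg}
\\
Let $\sigma\in S$ lie over a point $p$ for which the quartic $q$ in
\eqref{eqn:Sp} is smooth. We call $\sigma$ \emph{good} if it is a good point of
$S_p$ in the sense of \S\ref{sec:dp2}. We call $\sigma$ \emph{regular} if
$v\neq0$, $A\neq0$, and the differential $d\rho_\sigma$ is surjective and is
injective on $T_\sigma S_p$.

If $\sigma$ is regular, then $d\rho(T_\sigma S_p)$ is a hyperplane in
$T_{\rho(\sigma)}X$. Its preimage in $T_\sigma S$ is a hyperplane that contains
$T_\sigma S_p$. So this preimage equals $d\pi^{-1}(N_\sigma)$ for a unique
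hyperplane $N_\sigma\subset T_pX$.
\Mend
\end{definition}

The good points form a dense open subset of $S$ by \S\ref{sec:dp2} and
Proposition~\ref{prp:S}. The same holds for the regular points, by
Lemma~\ref{lem:dom}, Lemma~\ref{lem:fin} and generic smoothness.

\begin{proposition}
\textbf{(parametrization from a rational curve)}
\label{prp:curve}
\\
Let $\gamma\colon\AA^1\dashrightarrow S$ be a rational map over $k$ such that
$\gamma(0)$ is defined and is a good point. Put $p:=\pi(\gamma(0))$. If there is a
regular point $\sigma\in S_p$ with $(\pi\circ\gamma)'(0)\notin N_\sigma$, then $X$
is $k$-unirational.
\end{proposition}

\begin{proof}
Let $C\subset\AA^1$ be a neighborhood of $0$ that is mapped by $\gamma$ to good
points, and let $Y\to C$ be the pullback of $S\to X$ along $\pi\circ\gamma$. Then
$Y$ is smooth and irreducible of dimension $n$. The generic fiber of $Y\to C$ is
given by \eqref{eqn:Sp} over the field $k(\tau)$ of $C$, and $\gamma$ is a good
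$k(\tau)$-point of it. By Lemma~\ref{lem:dp2}, this fiber is
$k(\tau)$-unirational. Hence $Y$ is $k$-unirational.

The image of $T_{(0,\sigma)}Y$ in $T_\sigma S$ contains $T_\sigma S_p$, as well as
a vector over $(\pi\circ\gamma)'(0)$. The map $d\rho$ sends $T_\sigma S_p$ onto a
hyperplane, and sends this vector to a vector outside the hyperplane. So the
composition $Y\to S\dashrightarrow X$ has surjective differential at
$(0,\sigma)$, and is therefore dominant.
\end{proof}

Points of order three also play a special role for surfaces in \cite{svl}.

\begin{lemma}
\textbf{(points of order three)}
\label{lem:flex}
\\
If some elliptic curve $E_u$ with $u\in k^{n-1}$ has a $k$-point of order three,
then $W$ has a smooth $k$-point. Such a curve exists if $k$ is algebraically
closed or real closed.
\end{lemma}

\begin{proof}
A point of order three is a point $p\in X^\circ(k)$ with $\psi(p)=0$. Let
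$w=(0,0,1)$. By \eqref{eqn:phi} and \eqref{eqn:y34}, at $(p,w)$ we have
\[
y_4=\tfrac12\varphi_2=0
\qquad\text{and}\qquad
\frac{\partial y_4}{\partial x}=\tfrac12\varphi_3=\frac{3}{2y}\neq0.
\]
Thus $(p,w)$ is a smooth $k$-point of $W$.

The second assertion is clear for algebraically closed fields. Suppose that $k$
is real closed. We choose $u$ with $\Delta(1,u)\neq0$, and let $x_0$ be the
largest root in $k$ of $G(u,x)$. This root is simple, so $\psi=-G_x^2<0$ at
$x_0$. Hence $\psi$ has a root $x>x_0$. There $G(u,x)$ is positive, and thus a
nonzero square.
\end{proof}

\begin{theorem}
\textbf{(unirationality of del Pezzo varieties of degree one)}
\label{thm:main}
\\
Let $X$ be a del Pezzo variety of degree one and dimension $n\geq3$, over a large
field $k$ of characteristic zero. Then $X$ is $k$-unirational in each of the
following cases:
\begin{enumerate}[topsep=0pt,itemsep=0pt,label=(\roman*)]
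\item the field $k$ is algebraically closed or real closed,
\item one of the elliptic curves $E_u$ with $u\in k^{n-1}$ has a $k$-point of
order three,
\item the variety $W$ in Definition~\ref{def:W} has a smooth $k$-point.
\end{enumerate}
\end{theorem}

\begin{proof}
By Lemma~\ref{lem:flex} it suffices to treat case (iii). Since $k$ is large and
$W$ is geometrically integral, the $k$-points are dense in $W$, and hence in $S$.
Let $S^*\subset S$ be the dense open set of points that are both good and
regular, and choose $\sigma\in S^*(k)$.

The variety $S^*$ is smooth, so it is an open subset of a smooth projective
variety $V$ over $k$. By Proposition~\ref{prp:S}.b), the variety $V$ is rationally
connected. We apply Proposition~\ref{prp:rc}.c) to the hyperplane
$d\pi^{-1}(N_\sigma)\subset T_\sigma V$. We obtain a $k$-morphism
$\gamma\colon\PP^1\to V$ such that $\gamma(0)=\sigma$ and
$(\pi\circ\gamma)'(0)\notin N_\sigma$. The theorem now follows from
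Proposition~\ref{prp:curve}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:main}]
~\\
Let $k$ be $\RR$ or $\CC$, and let $X$ be a del Pezzo variety over $k$ of
dimension $n\geq3$ and degree $d$, with a $k$-point. We claim that $X$ is
$k$-unirational.

If $d=1$, then this is Theorem~\ref{thm:main}.(i). If $d=2$, then we apply
Lemma~\ref{lem:dp2}, since $X(k)$ is dense and so contains a good point.
If $d\geq3$, then we embed $X$ by $|H|$ and choose a smooth curve section through
a $k$-point. The surface sections that contain this curve form a $\PP^{n-2}$. The
generic one is a del Pezzo surface of degree $d$ over $k(\PP^{n-2})$, with a
rational point and with function field $k(X)$. Such a surface is unirational
(see \cite[Theorems~29.4 and~30.1]{man} and \cite[Theorem~1.1]{kol02}).
This proves the claim.

a) A Fano manifold of index at least $n$ is a projective space or a quadric
\cite{ko}, and complex del Pezzo surfaces are rational. The remaining cases are
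covered by the claim.

b) An $\RR$-unirational variety has real points, and the converse is the claim.
If $d=1$, then the base point of $|H|$ is real.

c) The archimedean completions are covered by Theorem~\ref{thm:main}.(i). The
smooth locus of $W$ is geometrically integral. By the Lang--Weil estimates and
Hensel's lemma, it has a point over all but finitely many non-archimedean
completions. We conclude with Theorem~\ref{thm:main}.(iii).
\end{proof}

\begin{remark}
\textbf{(scope of the method)}
\\
Both threefolds in Example~\ref{exm:S} have a rational point of order three,
namely $(u,x,y)=(0,0,1)$. So they are unirational over every $p$-adic field. We do
not know whether the hypothesis in Theorem~\ref{thm:main}.(iii) holds for every
$X$ over a $p$-adic field. For $n=2$, the general fiber $S_p$ is a curve of genus
one, and the proof does not apply. We also make no claim about quartic threefolds
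and sextic double solids, where the analogue of $S_p$ is only a curve.
\Mend
\end{remark}

\section{Computing parametrizations}
\label{sec:alg}

In this section $n=3$ and $k$ is any field of characteristic zero. We show that a
line on $X$ can supply the curve $\gamma$ in Proposition~\ref{prp:curve}, so that
$k$ does not need to be large.

Let $\cP$ be the variety of triples $(f,g,\lambda)$, where
\[
\lambda(\tau)=\bigl(u+v\tau,~x(\tau),~y(\tau)\bigr),
\qquad v_1\neq0,\quad\deg x\leq2,\quad\deg y\leq3,
\]
lies on the hypersurface \eqref{eqn:X}. We call $\lambda$ a \emph{line}. The
coefficients of $\lambda$ and $f$, and those of the monomials of $g$ that contain
$z_2$, can be chosen freely. They determine the other seven coefficients of $g$.
Thus $\cP$ is an open subset of an affine space over $\QQ$.

Every smooth $X$ contains lines over $\kb$, namely the exceptional curves on a
general member of $|H|$ \cite[Section~2]{svl}. Hence $\cP$ dominates the space of
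pairs $(f,g)$, and $X$ is smooth for a general point of $\cP$.

\begin{algorithm}
\textbf{(parametrization of a double Veronese cone)}
\label{alg:par}
\begin{itemize}[topsep=0pt,itemsep=0pt]
\item \textbf{Input:} A $k$-point $(f,g,\lambda)$ of the open set
$\cP^\circ\subset\cP$ in Theorem~\ref{thm:alg}.
\item \textbf{Output:} A dominant rational map $\AA^3\dashrightarrow X$ over $k$,
in the variables $\tau$, $e_1$ and $e_2$.
\item \textbf{Method:}
\begin{enumerate}[topsep=0pt,itemsep=0pt]
\item Put $p:=\lambda(\tau)$ and compute the forms $y_1,\ldots,y_4$ of
\S\ref{sec:lines} over $k(\tau)$.
\item Complete the square in $y_4$ to get the surface $\beta^2=q(c)$ in
\eqref{eqn:Sp}, where $c=(v_1,v_2,a)$. Let $\omega$ be its point with
$w=\bigl(v,\,x'(\tau),\,\frac12x''(\tau)\bigr)$.
\item Compute $\sigma:=\nu_{e_2}(\nu_{e_1}(\omega))$ as in \S\ref{sec:dp2}, and
write $\sigma$ in the coordinates $(v,a,b)$.
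\item Compute $A$ and $B$ from $F(\ell_{p,\sigma})=t^5(As+Bt)$ and
\textbf{return} $\ell_{p,\sigma}(B,-A)$.
\Mend
\end{enumerate}
\end{itemize}
\end{algorithm}

\begin{theorem}
\label{thm:alg}
There is a dense open subset $\cP^\circ\subset\cP$, defined over $\QQ$, on which
$X$ is smooth and Algorithm~\ref{alg:par} is correct. In particular, the pairs
$(f,g)$ over $\QQ$ for which $X$ is smooth and $\QQ$-unirational are Zariski dense
in the space of all pairs.
\end{theorem}

\begin{proof}
Let $\gamma(\tau):=(p,\omega)$ be as in steps (1) and (2). The corresponding
weighted line is $t\mapsto\lambda(\tau+t)$. It lies on $X$, and so $y_4$ vanishes
at $\gamma(\tau)$. We define $\cP^\circ$ by three conditions:
\begin{enumerate}[topsep=0pt,itemsep=0pt,label=(\roman*)]
\item $X$ is smooth,
\item $\gamma(0)$ is a good point of $S$,
\item there is a regular point $\sigma\in S_{\lambda(0)}$ with
$\lambda'(0)\notin N_\sigma$.
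\end{enumerate}
Under these conditions the algorithm is correct, by Lemma~\ref{lem:dp2} and the
proof of Proposition~\ref{prp:curve}.

Conditions (ii) and (iii) also make sense if $X$ is singular. Indeed, $X^\circ$ is
always smooth, and the residual point is a smooth point of $X$ when $v\neq0$ and
$A\neq0$, as it comes from a simple root. Condition (ii) is open. Where it holds,
the surfaces $S_{\lambda(0)}$ form a smooth family, and the points $\sigma$ in
(iii) form an open subset of this family. So (ii) and (iii) together define an
open subset of $\cP$. Since $\cP$ is irreducible and (i) holds on a dense open
subset, it remains to find one triple over $\bar\QQ$ that satisfies (ii) and (iii).

We start with any smooth $X$ and a regular point $\sigma=(p,w^*)$, where
$p=(u,x,y)$ and $w^*=(v^*,a^*,b^*)$. The map $S_p\to\PP(T_pX)$ is surjective.
Therefore we can choose a good point $w=(v,a,b)$ of $S_p$ such that $v_1\neq0$,
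the vector $v$ is not proportional to $v^*$, and $(v,a)\notin N_\sigma$. Let
$h(z)$ be the linear form with
\[
h(1,u)=0,\qquad h(0,v^*)=0,\qquad h(0,v)=1.
\]
Then $h(\ell_{p,w})=t$ and $h(\ell_{p,w^*})=0$. Let $A$ and $B$ be the values at
$(p,w)$, and replace $g$ by $g+h^5(Az_0+Bh)$. The new hypersurface contains the
line $\lambda(\tau):=\ell_{p,w}(1,\tau)$.

The added term vanishes to order five at $u$. So it does not change $E_u$ or the
forms $y_1,\ldots,y_4$ at $p$, and thus (ii) holds. The added term also vanishes to
order five along $\ell^*:=\ell_{p,w^*}$. So it changes neither $F(\ell^*)$ nor the
map $D$ at $\ell^*$. By \eqref{eqn:T} and \eqref{eqn:drho}, the point $\sigma$
remains regular, with the same hyperplane $N_\sigma$. Hence (iii) holds.

The last assertion follows, because $\cP^\circ(\QQ)$ is dense in $\cP$ and $\cP$
dominates the space of pairs.
\end{proof}

\end{document}
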